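# Ample cotangent bundles and hyperbolicity of dynamical moduli spaces of high level

Claude

*Autonomous unpublished manuscript*

## Introduction

We prove that the compactified moduli space of rational maps with a marked cycle of large period has ample cotangent bundle modulo its boundary, and is Kobayashi hyperbolic modulo its boundary.

Let $k$ be an algebraically closed field and $d\ge2$. Denote by $\mathrm{Rat}_d$ the variety of endomorphisms of $\mathbb P^1$ of degree $d$, and by $M_d=\mathrm{Rat}_d/\mathrm{PGL}_2$ their affine moduli space [Si1]. A *family of level $n$* over a smooth quasi-projective variety $U$ consists of a morphism $f:U\to \mathrm{Rat}_d$ and marked points $z_1,\dots,z_n:U\to\mathbb P^1$, distinct at every point of $U$, such that
$$f(z_i)=z_{\tau(i)}$$
for some self-map $\tau$ of $\{1,\dots,n\}$. We write $\pi:U\to M_d$ for the moduli map. The data $(f,z_1,\dots,z_n)$ with given $\tau$ and $(z_1,z_2,z_3)=(0,1,\infty)$ form the portrait moduli space $M_d[\tau]$ of Doyle and Silverman [DS], which is quasi-finite over $M_d$. If $\tau$ is an $n$-cycle, we denote it by $M_d(n)$.

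These spaces are the dynamical analogues of locally symmetric varieties with level structure. For the latter, the following is known when the level is high.

| | |
|---|---|
| Tai, Mumford [Mu1] | the variety is of general type |
| Nadel [Na] | entire curves in a compactification lie in the boundary |
| Rousseau [Ro] | Kobayashi hyperbolicity modulo the boundary |
| Brunebarbe [Br] | positivity of the cotangent bundle; all subvarieties are of general type |
| Deng [Dn] | the big Picard theorem modulo the boundary |

Much less has been published on the dynamical side. It has been asked whether $M_d(n)$ is of general type for large $n$ (cf. [Si2], [BCE]). Blanc, Canci and Elkies [BCE] showed that $M_2(n)$ is rational for $n\le5$ and of general type for $n=6$. Doyle and Poonen [DP] proved that the gonality of the dynatomic curves of $z^d+c$ tends to infinity, and Ji and Xie [JX] treated an arbitrary fixed non-isotrivial one-parameter family. We consider the stronger problem of ampleness and hyperbolicity, with a level that is independent of the family.

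A vector bundle $\mathcal E$ on a projective variety $X$ is called *ample over* an open set $V$ if $S^m\mathcal E\otimes H^{-1}$ is generated over $V$ by its global sections, for some $m>0$ and some very ample $H$.

**Theorem A.** *There is an integer $n_0$, depending only on $d$ and on the characteristic of $k$, with the following property. Let $U$ carry a family of level $n\ge n_0$ with $\pi$ quasi-finite, and let $X$ be a smooth projective compactification of $U$. Then $\Omega_X$ is ample over the open subset of $U$ where $\pi$ is unramified.*

*If $U$ is a smooth subvariety of $M_d(n)$, then $\Omega_X$ is ample over the whole of $U$.*

**Theorem B.** *Let $k=\mathbb C$, let $U$ carry a family of level $n\ge n_0$ with $\pi$ quasi-finite, and let $X$ be any projective compactification of $U$.*

(i) *$X$ is Kobayashi hyperbolic modulo $X\setminus U$, i.e., the Kobayashi pseudodistance satisfies $d_X(x,y)>0$ whenever $x\in U$ and $y\ne x$.*

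(ii) *Every holomorphic map from the punctured disc to $X$ whose image meets $U$ extends over the puncture.*

Over $\mathbb C$ the space $M_d(n)$ is smooth (Lemma 1.7), so both theorems apply to its components. No logarithmic poles are allowed in Theorem A, and the discs in Theorem B may cross the boundary infinitely often.

Taking determinants in Theorem A, we see that over $\mathbb C$ every positive-dimensional subvariety of $M_d[\tau]$ is of general type when $n\ge n_0$. In particular the question above has a positive answer. Our $n_0$ is very large, and we obtain nothing for small periods.

For locally symmetric varieties, logarithmic poles are removed by high ramification along the boundary. Such ramification is not available here. Instead we show that, along a divisor of bad reduction, most marked points gather in a bounded number of deep clusters, provided that their energy is small. We then average interpolation determinants of the marked points. The clusters make the resulting symmetric differential vanish along that divisor, and a rational function whose orders are the energies removes all remaining poles.

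The energy and mixing estimates are adapted from Baker–Rumely [BR] and Favre–Rivera-Letelier [FR1], [FR2]. The idea of playing the distribution of small points at bad places against a conductor appears in Hindry–Silverman [HS] and Looper [Lo].

## 1. Preliminaries

Fix a family of level $n\ge3$ over $U$ and a smooth projective compactification $X$. Put $K=k(X)$ and $Z=\{z_1,\dots,z_n\}\subset\mathbb P^1(K)$. Let $Y$ be a prime divisor of $X$ and $v=\mathrm{ord}_Y$. We extend $(K,v)$ to an algebraically closed, spherically complete field $\mathbb K$ with value group $\mathbb R$.

Let $\mathsf P$ be the Berkovich projective line over $\mathbb K$, and $\mathsf H=\mathsf P\setminus\mathbb P^1(\mathbb K)$, with its path metric normalized by $v$. Every point of $\mathsf H$ is the Gauss point of some coordinate. A *direction* at $t$ is a component of $\mathsf P\setminus\{t\}$. For $\zeta\in\mathsf H$, let $(x|y)_\zeta$ be the length of $[\zeta,x]\cap[\zeta,y]$, which is also the distance from $\zeta$ to $[x,y]$. If $\zeta$ is the Gauss point and $x,y\in\mathbb P^1(\mathbb K)$ are represented by primitive vectors $P,Q$, then $(x|y)_\zeta=v(P\wedge Q)$.

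The facts recalled from here to (3) are standard and hold in every characteristic (cf. [BR], Chapters 9 and 10, and [FR2]).

The map $f$ is $d$-Lipschitz on $\mathsf H$, and the inverse image of a connected open set has at most $d$ components. There is a surjection $w\mapsto f_*w$ from the directions at $t$ to those at $f(t)$, with $f(w)\supset f_*w$. The canonical probability measure $\mu$ satisfies $f^*\mu=d\mu$ and $f_*\mu=\mu$, and has no atom in $\mathbb P^1(\mathbb K)$. If $f$ has good reduction in some coordinate, then $\mu$ is the Dirac mass at its Gauss point.

Choose a *median* $o\in\mathsf H$ of $\mu$, i.e., a point at which every direction has mass at most $1/2$. In a coordinate with Gauss point $o$, let $F=(F_0,F_1)$ be a normalized lift of $f$: its coefficients are integral and one of them is a unit. Put
$$h=v(\mathrm{Res}\,F).$$
Then $h=0$ if and only if $f$ has potentially good reduction, and in that case $\mu$ is concentrated at $o$.

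For a signed measure $\lambda$, put $V_\lambda(x)=\int(x|y)_o\,d\lambda(y)$. If $\lambda$ has total mass zero, then $V_{f^*\lambda}-V_\lambda\circ f$ is constant on $\mathsf H$. Put $u=V_\mu$, and $\varphi(x)=v(F(P))$ for a primitive vector $P$ representing $x$. Then $0\le\varphi\le h$, and
$$\varphi(x)=\sum_{f(\zeta)=o}(x|\zeta)_o,\qquad u=\sum_{i\ge0}d^{-i-1}\varphi\circ f^i+\text{const}, \tag{1}$$
where the $d$ preimages are counted with multiplicity. These formulas extend to $\mathsf P$. Since $u(o)=0$, we have $0\le u\le h$.

Let $G(P)=\lim d^{-j}v(F^j(P))$. The Arakelov–Green function
$$g(x,y)=v(P\wedge Q)-G(P)-G(Q)+\frac{v(\mathrm{Res}\,F)}{d(d-1)} \tag{2}$$
is independent of the coordinate and of the scalings of $F,P,Q$. It equals $(x|y)_o-u(x)-u(y)+\int u\,d\mu$.

For $t\in\mathsf H\setminus\{o\}$, put $B_t=\{x: t\in[o,x]\}$ and $\mu(t)=\mu(B_t)$. With $dt$ the length measure, we have $u(x)=\int_{[o,x]}\mu(t)\,dt$ and
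$$g(x,y)=\int\big(1_{B_t}(x)-\mu(t)\big)\big(1_{B_t}(y)-\mu(t)\big)\,dt. \tag{3}$$

**Definition 1.1.** The *energy* of $Z$ along $Y$ is
$$E=\frac1{n(n-1)}\sum_{i\ne j}g(z_i,z_j).$$
We denote by $\Gamma$ the sum of the prime divisors $Y$ with $h>0$. It is disjoint from $U$.

We shall use formal products with rational exponents. Orders of vanishing extend to them by linearity, and a sufficiently divisible power is an ordinary product.

**Lemma 1.2.** (i) *There is $\delta\in K^*\otimes\mathbb Q$ such that $v(\delta)=E$ for every $Y$. It has no zeros or poles on $U$.*

(ii) *There is an integer $e_0>0$, depending only on $d$ and the characteristic, such that $h=0$ or $h\ge1/e_0$.*

*Proof.* (i) We compute (2) with lifts $F,P_i$ defined over $K$. Write $F(P_i)=c_iP_{\tau(i)}$. Then $dG(P_i)=v(c_i)+G(P_{\tau(i)})$. Hence $G(P_i)$ is a rational linear combination of the $v(c_j)$, with coefficients independent of $Y$. This gives $\delta$. If $Y$ meets $U$, then $f$ has good reduction and the $z_i$ have distinct reductions, so $E=0$.

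(ii) Choose $e_0$ such that the $\mathrm{SL}_2$-invariant forms of degree $2de_0$ have no common zero on the semistable locus of $\mathbb P^{2d+1}\supset\mathrm{Rat}_d$. By semistable reduction ([Mu2], Lemma 5.3), some conjugate of $f$ has a normalized lift $F^\flat$ with semistable reduction. So $I(F^\flat)$ is a unit for one such form $I$.

The value of $I/\mathrm{Res}^{e_0}$ at $f$ is invariant under conjugation and lies in $K^*$. Its valuation is the integer $-e_0v(\mathrm{Res}\,F^\flat)$, and is at least $-e_0h$. If this integer is zero, then $f$ has potentially good reduction and $h=0$. Otherwise $e_0h\ge1$. **Q.E.D.**

For $j\ge0$, let
$$T_j=\{o\}\cup\{t:\mu(t)\ge d^{-j}/2\}.$$
This is the set of points at which every direction has mass at most $1-d^{-j}/2$. Since $\int\mu(t)^2dt=\int u\,d\mu\le h$, it is a finite tree of length at most $4d^{2j}h$. We have
$$f^{-1}(T_j)\subset T_{j+1}. \tag{4}$$
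Indeed, suppose $t\neq o$ and $f(t)\in T_j$. Then $f(B_t)$ contains $f(t)$ and all but at most one of the directions at $f(t)$. So $\mu(t)\ge\mu(f(B_t))/d\ge d^{-j-1}/2$.

We say that a continuous function *factors through* $T_j$ if it is constant on each component of $\mathsf P\setminus T_j$. By (4), if $\chi$ factors through $T_j$, then $\chi\circ f$ factors through $T_{j+1}$.

Let $\nu$ be the uniform probability measure on $Z$, and $\nu(t)=\nu(B_t)$. Let $j(n)$ be the largest $j$ with $d^{3j}\le n-1$, and put $\kappa_n=3d^{-j(n)}$. Note that $\kappa_n\to0$.

**Lemma 1.3.**
$$E\ge\int_{T_{j(n)}}(\nu(t)-\mu(t))^2\,dt-\kappa_nh.$$

*Proof.* Put $j=j(n)$. By (3), $E$ is the integral of
$$\frac{\nu(n\nu-1)}{n-1}-2\nu\mu+\mu^2=(\nu-\mu)^2-\frac{\nu(1-\nu)}{n-1}.$$
The integral of the last fraction over $T_j$ is at most $d^{2j}h/(n-1)\le d^{-j}h$.

Outside $T_j$ the integrand is at least $-2\nu\mu$. The integral of $\nu\mu$ there is the average of $u(z_i)-u(z_i')$, where $z_i'$ is the retraction of $z_i$ to $T_j$. By (1) and (4), $\varphi\circ f^s$ factors through $T_j$ for $s<j$. Hence
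$$u(z_i)-u(z_i')\le\sum_{s\ge j}d^{-s-1}h\le d^{-j}h .$$
**Q.E.D.**

**Definition 1.4.** A subset $C\subset Z$ is a *cluster of depth $L$ at $\zeta$* if $(z|z')_\zeta\ge L$ for all distinct $z,z'\in C$. A *vertex* is the branch point of the tree spanned by three distinct points of $Z$.

A vertex $\zeta$ is the Gauss point of a coordinate defined over $K$. Therefore $(z|z')_\zeta$ is an integer for distinct $z,z'\in Z$.

**Lemma 1.5.** *For $0<\alpha<1$ there are positive constants $M,\rho,\eta,n_1$, depending only on $d$ and $\alpha$, with the following property. If $h>0$, $E\le\eta h$ and $n\ge n_1$, then for every $\zeta\in\mathsf H$, all but at most $\alpha n$ points of $Z$ are covered by $M$ clusters of depth $\rho h$ at $\zeta$.*

*Proof.* First we find a long segment in $T_1$. Suppose for instance that $F_0$ has a unit coefficient, and let $x_1,\dots,x_d$ be its roots. The product formula for the resultant gives $h=\sum\varphi(x_i)$. By (1), some preimage of $o$ is at distance at least $h/d^2$ from $o$, and by (4) it lies in $T_1$.

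Put $r=h/(3d^2)$. On the segment from $o$ to this preimage, take $p_1,p_2,p_3$ at distances $r,2r,3r$ from $o$. Define
$$\chi^+(x)=\frac{(x|p_3)_o-(x|p_2)_o}{r},\qquad \chi^-(x)=1-\frac{(x|p_1)_o}{r}.$$
These functions take values in $[0,1]$, factor through $T_1$, are $1/r$-Lipschitz, and have $\mu$-mean at least $1/(2d)$. The sets $\{\chi^+>0\}$ and $\{\chi^->0\}$ are connected and open, and are at distance $r$ from each other. So for each $i\ge0$ we can choose $\chi_i\in\{\chi^+,\chi^-\}$ such that $W_i=\{\chi_i>0\}$ is at distance at least $r/2$ from $f^i(\zeta)$.

Next we estimate covariances with respect to $\mu$. Let $\chi,\chi'\in\{\chi^+,\chi^-\}$ and $\lambda=(\chi'-\int\chi'd\mu)\mu$. Then $\lambda$ has mass zero and $|V_\lambda|\le u\le h$. The covariance of $\chi$ and $\chi'\circ f^s$ is the integral of $\chi$ against $d^{-s}(f^s)^*\lambda$. By the definition of $\chi$, this is $1/r$ times a difference of two values of $d^{-s}V_\lambda\circ f^s$. Thus
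$$|\mathrm{Cov}(\chi,\chi'\circ f^s)|\le\frac{2h}{rd^s}=6d^{2-s}.$$

Take an integer $l\ge800d^3/\alpha$, and put
$$S=\sum_{i=0}^{l-1}\chi_i\circ f^i,\qquad \Phi=\min(1,S).$$
Since $\mu$ is invariant, $S$ has mean at least $l/(2d)$ and variance at most $25dl$. Chebyshev's inequality gives $\mu(S<1)\le400d^3/l$, so $\int\Phi\,d\mu\ge1-\alpha/2$.

The function $\Phi$ factors through $T_l$ and is $d^l/r$-Lipschitz. If $j(n)\ge l$, then Lemma 1.3 and the Cauchy–Schwarz inequality give
$$\Big|\int\Phi\,d(\nu-\mu)\Big|=\Big|\int_{T_l}\Phi'(t)(\nu(t)-\mu(t))\,dt\Big|\le 6d^{2l+2}(\eta+\kappa_n)^{1/2}.$$
For $\eta$ small and $n$ large this is at most $\alpha/2$. Hence $\nu(\Phi>0)\ge1-\alpha$.

Finally, $\{\Phi>0\}$ is the union of the components of the sets $f^{-i}(W_i)$, $i<l$. There are at most $d^l$ of them. Each is at distance at least $r/(2d^l)$ from $\zeta$, and contains the segment joining any two of its points. So we can take $M=d^l$ and $\rho=1/(6d^{l+2})$. **Q.E.D.**

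When $h$ is small, these clusters are too shallow to compensate a logarithmic pole. We deepen them by using the discreteness of $v$.

**Lemma 1.6.** *For $0<\alpha<1$ and an integer $c\ge0$, there are positive constants $M,\rho,\eta,n_1$, depending only on $d,\alpha,c$, with the following property. If $h>0$, $E\le\eta h$ and $n\ge n_1$, then for every vertex $\zeta$, all but at most $\alpha n$ points of $Z$ are covered by $M$ clusters of depth $c+\rho h$ at $\zeta$.*

*Proof.* The case $c=0$ follows from Lemma 1.5. Assume the result for $c$, and apply it with $\alpha/2$. We obtain $M_1$ clusters of depth $c+\rho h$. Those with at most one point have every depth.

Let $C$ be one of the others, and let $\zeta'$ be the point where the paths from $\zeta$ to the points of $C$ first separate. Its distance from $\zeta$ is at least $c+\rho h>0$. As $\zeta$ is a vertex, the direction at $\zeta'$ containing $\zeta$ meets $Z$. So $\zeta'$ is a vertex too.

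Apply Lemma 1.5 at $\zeta'$ with $\alpha/(2M_1)$. The resulting clusters $C'$ have positive depth at $\zeta'$, hence depth $1$ by integrality. For distinct $z,z'\in C\cap C'$,
$$(z|z')_\zeta=\mathrm{dist}(\zeta,\zeta')+(z|z')_{\zeta'}\ge c+1+\rho h.$$
We replace each $C$ by the sets $C\cap C'$. This loses at most $\alpha n/2$ further points in all. **Q.E.D.**

The last lemma is an instance of Epstein's transversality principle [Ep]. It is needed only to see that $M_d(n)$ itself satisfies the hypotheses of our theorems.

**Lemma 1.7.** *If $k=\mathbb C$ and $n\ge3$, then $M_d(n)$ is smooth.*

*Proof.* Suppose that the equations $f(z_i)=z_{i+1}$ on $\mathrm{Rat}_d\times(\mathbb P^1)^n$ have dependent differentials at a cycle $Z$ of length $n$. Then there are covectors $\lambda_i$ at $z_{i+1}$, not all zero, with
$$\lambda_{i-1}=\lambda_i\circ df(z_i),\qquad \sum_i\lambda_i(\dot f(z_i))=0\quad\text{for all }\dot f\in H^0(f^*T_{\mathbb P^1}).$$
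By the first relation, no $\lambda_i$ is zero and no $z_i$ is critical. By the second and Serre duality, the $\lambda_i$ are the residues of a section of $\Omega_{\mathbb P^1}\otimes f^*\Omega_{\mathbb P^1}(Z)$.

Multiplying this section by $df$, we get a quadratic differential $\psi\neq0$ which vanishes on the ramification divisor. Both $\psi$ and $f_*\psi$ have only simple poles, on $Z$, and they have the same residues. So $f_*\psi=\psi$. The equality case of $\int|f_*\psi|\le\int|\psi|$ gives $f^*\psi=d\psi$ (cf. [DH]).

Now take a preimage of $z_2$ other than $z_1$, of local degree $e$. There $f^*\psi$ has order $e-2$, while $\psi$ has order at least $e-1$, a contradiction. **Q.E.D.**

## 2. The proof of Theorem A

Let $q\ge3$ be an integer, and put
$$a=2q+2,\qquad\theta=\frac{q+1}{2q+1},\qquad\varepsilon=\frac1{2(d+1)}.$$
For a tuple $A=(x_1,\dots,x_a)$ of distinct variable points of $\mathbb A^1$, let $D_A$ be the determinant whose $i$-th column is
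$$(1,\ x_i,\dots,x_i^{q+1},\ dx_i,\ x_i\,dx_i,\dots,x_i^{q-1}dx_i). \tag{5}$$
It is a symmetric differential of degree $q$. We put
$$\Delta_A=\prod_{i<j}(x_i-x_j),\qquad\omega_A=D_A/\Delta_A^{\theta}.$$
The determinant is the classical one of rational interpolation. The boundary orders found below are those of the Cornalba–Harris formula for the hyperelliptic Hodge class [CH], up to a factor $2$.

We check that $\omega_A$ is invariant under variable changes of coordinate. Represent $x_i$ by a vector $P_i$. Up to sign, the column (5) consists of the monomials of degree $q+1$ in $P_i$, and of $P_i\wedge dP_i$ times the monomials of degree $q-1$. Also $\Delta_A=\prod P_i\wedge P_j$.

Multiplying $P_i$ by a function $c$ multiplies $D_A$ by $c^{q+1}$ and $\Delta_A$ by $c^{2q+1}$. For an invertible matrix of functions $\gamma$, we have
$$\gamma P\wedge d(\gamma P)=\det\gamma\cdot P\wedge dP+\gamma P\wedge(d\gamma)P.$$
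The last term is quadratic in $P$, so it can be removed by row operations. Hence $\gamma$ multiplies $D_A$ by $(\det\gamma)^{(q+1)^2}$ and $\Delta_A$ by $(\det\gamma)^{(q+1)(2q+1)}$. It follows that $\omega_A^{2q+1}$ is a regular symmetric differential on $M_{0,a}$.

From now on, a *tuple* means an ordered $a$-tuple of distinct points of $Z$. The order $v(\omega_A)$ is computed in the symmetric powers of $\Omega_X$, without logarithmic poles.

**Lemma 2.1.** *Let $A=(x_1,\dots,x_a)$ be a tuple.*

(i) *For every vertex $\zeta$, we have $v(\omega_A)\ge-\sum_{i<j}(x_i|x_j)_\zeta$.*

(ii) *Let $e$ run over the bounded edges of the tree spanned by $A$. Let $\ell_e$ be the length of $e$, and $b_e\le q+1$ the number of points on its smaller side. Then*
$$v(\omega_A)\ge\frac1{12}\sum_e(b_e-1)\ell_e-q.$$

*Proof.* (i) Take a coordinate over $K$ with Gauss point $\zeta$, and primitive vectors $P_i\in K^2$. Then $v(D_A)\ge0$, $v(\Delta_A)=\sum(x_i|x_j)_\zeta$, and $\theta<1$.

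(ii) Consider a boundary divisor of $\overline M_{0,a}$ along which $b$ points collide, $2\le b\le q+1$. Near its generic point we can write these points as $ty_1,\dots,ty_b$, where $t$ is a local equation of the divisor. The other points stay finite, nonzero and distinct. So $\Delta_A$ has order $b(b-1)/2$.

We have $d(ty_i)=t(dy_i+y_i\,dt/t)$. Hence, with respect to logarithmic forms, the rows of the $b$ corresponding columns are divisible by powers of $t$ with exponents
$$0,1,1,2,2,\dots,q,q,q+1$$
in some order. By Laplace expansion, $D_A$ has logarithmic order at least the sum of the $b$ smallest exponents, which is $\lfloor b^2/4\rfloor$. Therefore $\omega_A$ has logarithmic order at least
$$\frac{b^2-1}4-\theta\,\frac{b(b-1)}2=\frac{(b-1)(2q+1-b)}{4(2q+1)}\ge\frac{b-1}{12}.$$

Now $A$ defines a morphism $\mathrm{Spec}\,\mathcal O_{X,Y}\to\overline M_{0,a}$. The target is smooth with normal crossing boundary. The boundary divisors through the image of the closed point correspond to the edges $e$, and their local equations have valuations $\ell_e$. A logarithmic one-form pulls back to a form with at most a simple pole along $Y$. Since $\omega_A$ has degree $q$, the inequality follows. **Q.E.D.**

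A tangent vector $\xi$ at a point of $U$ determines $\dot f\in H^0(f^*T_{\mathbb P^1})$ and velocities $\dot z_i$. In a coordinate in which all $z_i$ are finite, they satisfy
$$\dot z_{\tau(i)}=f'(z_i)\dot z_i+\dot f(z_i). \tag{6}$$
Let $w_i\in k^a$ be the vector (5) with $x_i=z_i$ and $dx_i=\dot z_i$. For use in Sect. 3 we also allow $\dot z_i=\infty$, and then we put $w_i=(0,\dots,0,1,z_i,\dots,z_i^{q-1})$.

**Lemma 2.2.** *Let $n>2(d+1)(2q+5)$. Let $f\in\mathrm{Rat}_d(k)$, and let $z_1,\dots,z_n\in k$ be distinct, with $f(z_i)=z_{\tau(i)}$. Let $\dot f\in H^0(f^*T_{\mathbb P^1})$ and $\dot z_i\in k\cup\{\infty\}$. Assume that at most $n/2$ of the $\dot z_i$ are infinite, and that (6) holds whenever $\dot z_i$ and $\dot z_{\tau(i)}$ are finite. Then one of the following holds.*

(a) *At least $(\varepsilon n)^a$ of the ordered tuples $(w_{i_1},\dots,w_{i_a})$ are bases of $k^a$.*

(b) *There is a regular vector field $R$ on $\mathbb P^1$ such that $\dot f=R\circ f-f'R$, and $\dot z_i=R(z_i)$ for more than $n/2$ indices $i$.*

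*Proof.* If every hyperplane misses at least $\varepsilon n$ of the $w_i$, we obtain (a) by choosing the vectors one after another. So suppose that a hyperplane contains more than $(1-\varepsilon)n$ of them. It is given by polynomials $P,Q$, not both zero, with $\deg P\le q+1$ and $\deg Q\le q-1$. It contains $w_i$ if and only if $Q(z_i)\dot z_i=P(z_i)$, which is to be read as $Q(z_i)=0$ when $\dot z_i=\infty$.

If $Q=0$, it contains at most $n/2+q+1<(1-\varepsilon)n$ of the vectors. So $Q\neq0$, and we put $R=P/Q$. With fewer than $\varepsilon n+q<n/2$ exceptions, the indices $i$ satisfy $Q(z_i)\ne0$ and $\dot z_i=R(z_i)$. As $\tau$ is at most $d$-to-one, more than
$$n-(d+1)(\varepsilon n+q)>(d+1)(q+5)$$
indices $i$ are such that neither $i$ nor $\tau(i)$ is exceptional. By (6), the function $R\circ f-f'R-\dot f$ vanishes at the corresponding points. Its degree is at most $(d+1)(q+1)+4d$, so it is identically zero.

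Regard $R$ as a rational vector field, with polar divisor $\Theta$. We have shown that $f^*R=df(R)+\dot f$ as rational sections of $f^*T_{\mathbb P^1}$. The left side has polar divisor $f^*\Theta$, and the poles of the right side are bounded by $\Theta$. Thus $d\deg\Theta\le\deg\Theta$, and $\Theta=0$. This gives (b). **Q.E.D.**

We call a set $\mathcal A$ of tuples *large* if $|\mathcal A|\ge(\varepsilon n)^a$. For a positive integer $\beta$, put
$$\sigma_{\mathcal A}=\delta^{\beta}\prod_{A\in\mathcal A}\omega_A^{1/|\mathcal A|}.$$

**Theorem 2.3.** *There are $q,\beta,n_0$, depending only on $d$ and the characteristic, with the following property. If $n\ge n_0$ and $\mathcal A$ is large, then $v(\sigma_{\mathcal A})\ge0$ for every prime divisor $Y$ of $X$, and $v(\sigma_{\mathcal A})>0$ if $Y\subset\Gamma$.*

*Proof.* Put $\alpha=(\varepsilon/4)^2$, and take $M,\rho,\eta,n_1$ from Lemma 1.6 with $c=48$. Choose $q$ such that
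$$a\ge4M,\qquad a^3\alpha^{-3}2^{-a}\le\tfrac12. \tag{7}$$
Then choose $\beta\ge\max\big(a^2\varepsilon^{-a},\,(q+1)e_0/\eta\big)$. Finally choose $n_0\ge n_1$ such that, for all $n\ge n_0$,
$$n>2(d+1)(2q+5),\qquad\beta\kappa_n<q\rho/48. \tag{8}$$
By Lemma 1.2,
$$v(\sigma_{\mathcal A})=\beta E+\frac1{|\mathcal A|}\sum_{A\in\mathcal A}v(\omega_A). \tag{9}$$

*Case* I. $h=0$. Then $g(x,y)=(x|y)_o$, so $E\ge0$. Let $\zeta$ be a vertex which is a median of $\nu$. We claim that
$$\sum_{i\ne j}(z_i|z_j)_\zeta\le\sum_{i\neq j}(z_i|z_j)_o\le n^2E.$$
Indeed, each sum equals $\int b(t)(b(t)-1)\,dt$, where $b(t)$ is the number of points of $Z$ beyond $t$, as seen from the base point. The integrands differ only on $[\zeta,o]$. Almost everywhere on this segment the two numbers are $b\le n/2$ and $n-b$ respectively, which proves the claim.

Summing Lemma 2.1(i) over $\mathcal A$, we get $\sum_{A\in\mathcal A}v(\omega_A)\ge-a^2n^aE$. Hence (9) is at least $(\beta-a^2\varepsilon^{-a})E\ge0$.

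*Case* II. $h>0$ and $E>\eta h$. By Lemma 2.1(ii), $v(\omega_A)\ge-q$ for every $A$. By Lemma 1.2(ii), (9) is at least $\beta\eta/e_0-q>0$.

*Case* III. $h>0$ and $E\le\eta h$. Put $L=48+\rho h$. For each vertex $\zeta$, fix a set $Z_\zeta\subset Z$ of at most $\alpha n$ points whose complement is a union of $M$ clusters of depth $L$ at $\zeta$. Call a tuple *good* if, for the vertex $\zeta$ of any three of its entries, at most $a/2$ entries lie in $Z_\zeta$.

To form a tuple which is not good, we choose three positions and their entries, then $a/2-3$ other positions with entries in $Z_\zeta$, and then the remaining entries. So the number of such tuples is at most
$$a^32^a\alpha^{a/2-3}n^a=a^3\alpha^{-3}2^{-a}(\varepsilon n)^a.$$
By (7), at least half of the tuples in $\mathcal A$ are good.

Let $A$ be good. Choose a branch point $\zeta$ of its tree at which no direction contains more than $a/2$ entries. At least $a/2$ entries lie in $M$ clusters of depth $L$ at $\zeta$. For $0<s<L$, consider the points $t$ of this tree at distance $s$ from $\zeta$, and let $b(t)$ be the number of entries beyond $t$. Then $1\le b(t)\le a/2$, and
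$$\sum_t(b(t)-1)\ge a/2-M\ge q/2.$$
Integrating over $s$, we get $\sum_e(b_e-1)\ell_e\ge Lq/2$. By Lemma 2.1(ii), $v(\omega_A)\ge Lq/24-q$.

The other tuples satisfy $v(\omega_A)\ge-q$, and $E\ge-\kappa_nh$ by Lemma 1.3. From (8) and (9),
$$v(\sigma_{\mathcal A})\ge-\beta\kappa_nh+\frac{Lq}{48}-q=\Big(\frac{q\rho}{48}-\beta\kappa_n\Big)h>0.$$
**Q.E.D.**

From now on we assume that $n\ge n_0$ and that $\pi$ is quasi-finite. We fix a very ample line bundle $H$ on $X$.

**Lemma 2.4.** *For some $N_1>0$, the line bundle $H^{-1}(N_1\Gamma)$ is generated over $U$ by global sections.*

*Proof.* Embed $M_d$ in $\mathbb A^s$, and write $\pi=(\pi_1,\dots,\pi_s)$. The $\pi_j$ are regular along every divisor of potentially good reduction. So $1,\pi_1,\dots,\pi_s$ are sections of $\mathcal O(N_0\Gamma)$ for some $N_0$.

Let $p:X'\to X$ be the normalized graph of the rational map to $\mathbb P^s$ which they define, and let $\mathcal L$ be the pullback of $\mathcal O(1)$. Then $p$ is an isomorphism over $U$, and $\mathcal L\subset p^*\mathcal O(N_0\Gamma)$, with equality over $U$.

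The points of $U$ are isolated in the fibers of $X'\to\mathbb P^s$. By Zariski's main theorem, the Stein factorization $X'\to W$ is an isomorphism over the image of $U$, which is open. As $\mathcal L$ comes from an ample bundle on $W$, Serre's theorem shows that $p^*H^{-1}\otimes\mathcal L^j$ is generated over $U$ for large $j$. We take $N_1=jN_0$. **Q.E.D.**

By Theorem 2.3, there is a positive integer $m'$ such that $\sigma_{\mathcal A}^{m'}$ is a global section of $S^m\Omega_X(-N_1\Gamma)$ for all large $\mathcal A$, where $m=qm'$. Let $s_j$ run over a basis of $H^0(H^{-1}(N_1\Gamma))$. We obtain finitely many sections
$$\sigma_{\mathcal A}^{m'}s_j\in H^0(X,S^m\Omega_X\otimes H^{-1}). \tag{10}$$
If a tangent vector $\xi$ of $U$ satisfies (a) of Lemma 2.2, then the set $\mathcal A$ of tuples with $D_A(\xi)\ne0$ is large. Hence one of the sections (10) does not vanish on $\xi$.

*Proof of Theorem A.* If $\xi$ satisfies (b) of Lemma 2.2, then $\dot f$ is tangent to the conjugacy class of $f$, so $d\pi(\xi)=0$. Where $\pi$ is unramified, this gives $\xi=0$.

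Suppose that $U\subset M_d(n)$ and that $\xi$ satisfies (b). By (6), the numbers $y_i=\dot z_i-R(z_i)$ satisfy $y_{\tau(i)}=f'(z_i)y_i$. One of them is zero and $\tau$ is a cycle, so all are zero. Three marked points are constant, so $R$ has three zeros and $R=0$. Thus $\xi=0$ again.

Let $V$ be the open set in either assertion of the theorem. We have shown that the sections (10) have no common zero on the nonzero tangent vectors of $V$. So the ideal which they generate in the symmetric algebra of $\Omega_V$ contains all terms of degree greater than some $m_0\ge m$. Hence, for large $l$, the sheaf $S^l\Omega_X\otimes H^{-1}$ is spanned over $V$ by products of $b$ sections (10) with local sections of $S^i\Omega_X\otimes H^{b-1}$, where $i\le m_0$ and $l=bm+i$. For large $l$ these last sheaves are globally generated. **Q.E.D.**

## 3. The proof of Theorem B

Let $k=\mathbb C$. We first suppose that $X$ is smooth. Give $H$ a hermitian metric whose curvature is a Kähler form $\omega_H$. For $\xi\in T_X$, put
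$$N(\xi)=\Big(\sum_\sigma\|\sigma(\xi)\|^2\Big)^{1/m},$$
where $\sigma$ runs over the sections (10). Then $N$ is continuous and homogeneous of degree $2$. As $X$ is compact, it is bounded by a constant multiple of $\omega_H$.

If $\gamma$ is a holomorphic map from a plane domain to $X$ with $N(\gamma')\not\equiv0$, then $\log N(\gamma')$ is subharmonic, and
$$i\partial\bar\partial\log N(\gamma')\ge\frac1m\gamma^*\omega_H\ge c\,N(\gamma')\,i\,dz\wedge d\bar z \tag{11}$$
for a constant $c>0$. By the Ahlfors–Schwarz lemma (cf. [De], §3), there is a constant $C$ such that every holomorphic map $\gamma$ from the unit disc to $X$ satisfies
$$N(\gamma'(z))\le\frac{C}{(1-|z|^2)^2}. \tag{12}$$

At ramification points of $\pi$, the function $N$ may vanish on nonzero vectors. We need a lower bound which remains valid near such points. We measure $d\pi$ by an embedding $M_d\subset\mathbb C^s$.

**Lemma 3.1.** *For every compact subset of $U$ there is $c'>0$ such that $N(\xi)\ge c'|d\pi(\xi)|^2$ for all tangent vectors $\xi$ at its points.*

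*Proof.* Otherwise there are vectors $\xi_j$, at points converging to some $x\in U$, such that $d\pi(\xi_j)\ne0$ and $N(\xi_j)/|d\pi(\xi_j)|^2\to0$. Choose a coordinate in which all $z_i(x)$ are finite, and consider the data $(\dot f,\dot z_i)$ of $\xi_j$.

For a regular vector field $R$, adding $(R\circ f-f'R,\ R(z_i))$ to these data preserves (6), the values of the $D_A$, and the image in $T M_d$. Rational maps have finite automorphism groups, so the vectors $R\circ f-f'R$ form a subbundle of rank $3$ of $T\,\mathrm{Rat}_d$. We may therefore assume that $\dot f$ is orthogonal to this subbundle, for a fixed hermitian metric.

Let $r_j$ be the maximum of $\|\dot f\|$ and the $\lceil n/2\rceil$-th largest of the numbers $|\dot z_i|$. Then $|d\pi(\xi_j)|=O(r_j)$, and $r_j>0$. Divide the data by $r_j$, and pass to a subsequence along which they converge, with the $\dot z_i$ converging in $\mathbb C\cup\{\infty\}$. The limit satisfies the hypotheses of Lemma 2.2. Moreover, either $\|\dot f\|=1$ in the limit, or at least $n/2$ of the $\dot z_i$ are nonzero.

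Alternative (b) would give $\dot f=0$ by orthogonality, hence $R=0$, and so $\dot z_i=0$ for more than $n/2$ indices. This is impossible. Thus the set $\mathcal A$ of tuples which give bases in the limit is large.

Let $A\in\mathcal A$. In the matrix of $D_A(\xi_j)/r_j^q$, divide each column whose velocity tends to infinity by that velocity. For large $j$ this does not increase the absolute value of the determinant, and the new determinant has a nonzero limit. Hence $|D_A(\xi_j)|/r_j^q$ is bounded away from zero.

The factors $\delta$ and $\Delta_A$ are units near $x$, and by Lemma 2.4 the twisting sections in (10) have no common zero there. So $N(\xi_j)/r_j^2$ is bounded away from zero, a contradiction. **Q.E.D.**

*Proof of Theorem B.* Now let $X$ be any projective compactification. Take a resolution $\widetilde X\to X$ which is an isomorphism over $U$. A holomorphic map from a plane domain to $X$ whose image meets $U$ lifts to $\widetilde X$, so the estimates above apply to it.

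(i) Let $x\in U$ and $y\neq x$. As $\pi$ is quasi-finite, $x$ has a relatively compact neighborhood $W$ in $U$ such that $y\notin\overline W$ and $\pi(x)\notin\pi(\partial W)$. By (12) and Lemma 3.1, there is a constant $C'$ such that every holomorphic disc $\gamma$ in $X$ satisfies
$$|(\pi\circ\gamma)'(z)|\le\frac{C'}{1-|z|^2}\qquad\text{whenever }\gamma(z)\in\overline W.$$
Consider a chain of discs from $x$ to $y$. The images of the corresponding geodesic segments form a path which must reach $\partial W$. Integrating up to the first point where it does so, we obtain
$$d_X(x,y)\ge\frac1{C'}\,\mathrm{dist}\big(\pi(x),\pi(\partial W)\big)>0.$$

(ii) We use the criterion of Deng, Lu, Sun and Zuo ([DLSZ], Theorem A, with empty boundary divisor). It states that a holomorphic map $\gamma$ from the punctured disc to a projective manifold extends over the puncture, provided there is a continuous, possibly degenerate Finsler metric for which $|\gamma'|\not\equiv0$, the function $\log|\gamma'|^2$ is locally integrable, and $i\partial\bar\partial\log|\gamma'|^2$ dominates the pullback of a Kähler form.

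We may assume that $\gamma$ is not constant. Since $\pi$ is quasi-finite, $\pi\circ\gamma$ is not constant either, so $N(\gamma')\not\equiv0$ by Lemma 3.1. By (11), the criterion applies to the lift of $\gamma$ and the metric $N^{1/2}$. **Q.E.D.**

## References

[BCE] J. Blanc, J. K. Canci, N. D. Elkies, *Moduli spaces of quadratic rational maps with a marked periodic point of small order*, arXiv:1305.1054.

[BR] M. Baker, R. Rumely, *Potential theory and dynamics on the Berkovich projective line*, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

[Br] Y. Brunebarbe, *A strong hyperbolicity property of locally symmetric varieties*, arXiv:1606.03972.

[CH] M. Cornalba, J. Harris, *Divisor classes associated to families of stable varieties, with applications to the moduli space of curves*, Ann. Sci. École Norm. Sup. 21 (1988).

[De] J.-P. Demailly, *Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials*, Proc. Sympos. Pure Math. 62, Part 2, 1997.

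[DH] A. Douady, J. H. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).

[DLSZ] Y. Deng, S. Lu, R. Sun, K. Zuo, *Picard theorems for moduli spaces of polarized varieties*, Math. Ann. 390 (2024).

[Dn] Y. Deng, *Big Picard theorems and algebraic hyperbolicity for varieties admitting a variation of Hodge structures*, arXiv:2001.04426.

[DP] J. R. Doyle, B. Poonen, *Gonality of dynatomic curves and strong uniform boundedness of preperiodic points*, Compos. Math. 156 (2020).

[DS] J. R. Doyle, J. H. Silverman, *Moduli spaces for dynamical systems with portraits*, arXiv:1812.09936.

[Ep] A. Epstein, *Transversality in holomorphic dynamics*, manuscript.

[FR1] C. Favre, J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006).

[FR2] C. Favre, J. Rivera-Letelier, *Théorie ergodique des fractions rationnelles sur un corps ultramétrique*, Proc. Lond. Math. Soc. 100 (2010).

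[HS] M. Hindry, J. H. Silverman, *The canonical height and integral points on elliptic curves*, Invent. Math. 93 (1988).

[JX] Z. Ji, J. Xie, *Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation*, arXiv:2607.12561.

[Lo] N. Looper, *The uniform boundedness and dynamical Lang conjectures for polynomials*, arXiv:2105.05240.

[Mu1] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[Mu2] D. Mumford, *Stability of projective varieties*, Enseign. Math. 23 (1977).

[Na] A. M. Nadel, *The nonexistence of certain level structures on abelian varieties over complex function fields*, Ann. of Math. 129 (1989).

[Ro] E. Rousseau, *Hyperbolicity, automorphic forms and Siegel modular varieties*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[Si1] J. H. Silverman, *The space of rational maps on $\mathbb P^1$*, Duke Math. J. 94 (1998).

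[Si2] J. H. Silverman, *Moduli spaces and arithmetic dynamics*, CRM Monogr. Ser. 30, Amer. Math. Soc., 2012.
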